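\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\J}{\mathcal J}
\newcommand{\Cn}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\title{Regular Intersections in the Multiple Membrane Problem in All Dimensions}
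\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R35; Secondary 35B65, 35J47, 49J40}
\keywords{Free boundary problems, multiple membranes, obstacle problem, gluing principle}
\begin{document}

\begin{abstract}
We consider $N$ ordered elastic membranes pressed together by constant forces. Savin and Yu showed that the free boundaries are $C^{1,\log}$ near a regular intersection if $N=3$ or if the dimension is two. We prove this for every $N$ in every dimension, with uniform estimates. The same conclusion holds wherever the common contact set has positive upper density. The main tool is a gluing principle for pairs of solutions, resembling the one proved by Ma for Alt--Phillips membranes. It gives a maximum principle for all gaps at once, and with it Lipschitz free boundaries. The logarithmic modulus then comes from a \L ojasiewicz inequality for the Weiss energy.
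\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Picture a stack of elastic membranes clamped along the boundary of a region $\Om$. Each one carries a constant vertical load, and the loads push the membranes toward each other. They may touch but cannot cross. At equilibrium, two consecutive membranes stay in contact on part of $\Om$ and peel apart along a free boundary.

With two membranes, the gap $g\ge0$ between them solves the obstacle problem
\[
 \Delta g=c\,\mathbf 1_{\{g>0\}},\qquad c>0,
\]
and the free boundary is smooth near points where the contact set has positive density \cite{Caf77}. With more membranes, the force that closes a gap depends on which of the other gaps are open. Thus the equation for one gap has a right-hand side that jumps across the free boundaries of the others. The question is what happens when several free boundaries pass through one point.

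\subsection{The forced membranes model}
Let $\Om\subset\R^d$ be open, with $d\ge2$, and let $N\ge2$. We study local minimizers $U=(u_1,\dots,u_N)$ of
\begin{equation}\label{eq:energy}
 \J(U,\Om)=\int_\Om\sum_{i=1}^N\omega_i\left(|\nabla u_i|^2+2f_iu_i\right)dx
 \qquad\text{subject to}\qquad u_1\ge\cdots\ge u_N,
\end{equation}
where
\begin{enumerate}
\item the forces are constants with $f_1>\cdots>f_N$;
\item the masses $\omega_i$ are positive constants.
\end{enumerate}
The usual problem has unit masses. We allow others because membranes that stay together act as one heavier membrane. The gaps and their free boundaries are
\[
 g_k=u_k-u_{k+1},\qquad \Gamma_k=\Om\cap\p\{g_k>0\},\qquad 1\le k<N.
\]
The weighted mean of the $u_i$ has Laplacian equal to the weighted mean of the $f_i$, and subtracting it does not affect the gaps. So we always assume
\begin{equation}\label{eq:mean}
 \sum_i\omega_iu_i=0,\qquad \sum_i\omega_if_i=0.
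\end{equation}
A \emph{solution} is a local minimizer with this normalization. The \emph{half-space cones} are the solutions
\[
 P_\nu(x)=\tfrac12(x\cdot\nu)_+^2\,f,\qquad f=(f_1,\dots,f_N),\quad |\nu|=1.
\]
A point $x_0$ is a \emph{regular intersection} if $r^{-2}U(x_0+rx)$ converges to some $P_\nu$ along a sequence $r\downarrow0$.

For unit masses, $2\sum_if_iu_i=\sum_kw_kg_k$ with $w_k=2(f_1+\cdots+f_k)$. Hence \eqref{eq:energy} is the endpoint $\gamma=1$ of the energies with potential $\sum_kw_kg_k^\gamma$, which Ma \cite{Ma26} studies for $0<\gamma<1$. The ordering of the forces is the strict concavity of $k\mapsto w_k$ used there.

\subsection{Background and related work}
Existence and $W^{2,p}$ regularity go back to Chipot and Vergara-Caffarelli \cite{CV85}. See \cite{Sil05} for two membranes, \cite{ARS05} for quasilinear operators, and \cite{LR09} for the growth of the gaps. Savin and Yu proved $C^{1,1}$ regularity and classified the blowups in the plane \cite{SY19}. They then showed that the free boundaries are $C^{1,\log}$ near a regular intersection, first for $N=3$ in all dimensions \cite{SY21} and later for all $N$ when $d=2$ \cite{SY23}. Here $C^{1,\log}$ means that the normal has modulus of continuity $C/|\log t|$. This modulus is optimal already for $N=3$ \cite{SY21}. To our knowledge the case $N\ge4$, $d\ge3$ has remained open, even for $C^1$ or Lipschitz regularity; compare the account in \cite[Section~1.2]{Ma26}.

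Our main tool resembles the gluing principle \cite[Proposition~4.2]{Ma26}. Under strict concavity of the weights, it forces a uniformly small gap to vanish in a smaller ball. Its proof adds the minimality inequalities of two competitors that move the membranes in opposite directions. At $\gamma=1$, the statement for one gap is the familiar non-degeneracy. We show that a similar principle holds when the gaps are compared with those of a \emph{second solution} instead of with zero. Again two opposite competitors are added, and concavity of the weights supplies the gain. We follow \cite[Section~2.3]{Ma26} and \cite{SY19} in passing to blocks of membranes.

Several other ingredients are classical. Obtaining monotonicity from an almost sign of $\p_eu-u$, and sliding the direction $e$, are devices of Caffarelli \cite{Caf98}; see also \cite{PSU12} and, for two phases, \cite{SUW07}. Lemma~\ref{lem:gap} is a known property of isotonic regression; see \cite{BBBB72,IN86}. The monotonicity formula is that of Weiss \cite{Wei99}, adapted to membranes in \cite{SY19}. Savin and Yu discovered that a second-order obstruction governs the logarithmic rate, and they used one-dimensional solutions with prescribed linear asymptotics \cite{SY21,SY23}. Deducing rates from a \L ojasiewicz inequality follows Simon \cite{Sim83}; see \cite{CSV18} for a related argument in the obstacle problem.

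\subsection{Main results}
The following hold for all $N\ge2$ and $d\ge2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \emph{Gluing of two solutions.} Let $U$ and $\widetilde U$ be solutions with forces $f$ and $(1+t)f$, $t>0$. If no gap of $\widetilde U$ exceeds the corresponding gap of $U$ by more than $ct$ in $B_1$, then none exceeds it at all in $B_{1/2}$ (Proposition~\ref{prop:gluing}). As a result, near $P_\nu$ every gap is monotone in a wide cone of directions (Proposition~\ref{prop:lip}).

\item \emph{Regular intersections.} If $U$ is close to $P_\nu$ in $B_1$, then all $\Gamma_k$ are $C^{1,\log}$ graphs near the origin, with uniform bounds (Theorem~\ref{thm:main}). In particular this holds near every regular intersection. The free boundaries need not actually meet.

\item \emph{Thick contact sets.} A homogeneous solution that vanishes on a set of positive measure is one-dimensional and vanishes on a half-space (Theorem~\ref{thm:cones}). Hence, if the common contact set of the membranes touching at a point has positive upper density there, their free boundaries are $C^{1,\log}$ and mutually tangent at that point (Corollary~\ref{cor:density}).
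\end{enumerate}
We do not treat points where the common contact set has density zero. For those, see \cite{SY21,SY23}.

\subsection*{AI Disclosure}
This paper was written by an AI system.

\section{Preliminaries}

From here on, a constant is \emph{universal} if it depends only on $d$, the masses and the forces. The letters $c,C$ denote positive universal constants. We write $x=(x',x_d)$ and $P=P_{e_d}$, and $\nabla'$ is the gradient in $x'$.

\subsection{The cone of ordered heights}
Let $E=\{a\in\R^N:\sum_i\omega_ia_i=0\}$, with the scalar product $\ip ab=\sum_i\omega_ia_ib_i$ and its norm $|a|$. Set
\[
 \delta_k(a)=a_k-a_{k+1},\qquad S_k(a)=\sum_{i\le k}\omega_ia_i,
\]
so that $S_0=S_N=0$ on $E$. Summation by parts gives
\begin{equation}\label{eq:abel}
 \ip ab=\sum_{k=1}^{N-1}\delta_k(a)S_k(b),\qquad a,b\in E.
\end{equation}
The cone of ordered heights and its dual are therefore
\[
 \Cn=\{a\in E:\delta_k(a)\ge0\text{ for all }k\},\qquad
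 \Cn^*=\{b\in E:S_k(b)\ge0\text{ for all }k\}.
\]
If $a\in\Cn\setminus\{0\}$, then $S_k(a)>0$ for $1\le k<N$. Also $\delta_k(f)>0$ for all $k$. Hence
\begin{equation}\label{eq:acute}
 \Cn\subset\Cn^*,\qquad \ip ab>0\ \text{ for }a,b\in\Cn\setminus\{0\},\qquad
 \ip fb\ge c|b|\ \text{ for }b\in\Cn^*.
\end{equation}
Let $\Pi$ be the nearest point projection of $E$ onto $\Cn$. It is characterized by
\begin{equation}\label{eq:proj}
 \Pi y\in\Cn,\qquad \Pi y-y\in\Cn^*,\qquad \ip{\Pi y}{\Pi y-y}=0.
\end{equation}
The point of $\Cn^*$ nearest to $y$ is $y+\Pi(-y)$. The function $|\Pi y|^2$ is $C^1$, with gradient $2\Pi y$.

\begin{lemma}\label{lem:gap}
For all $y\in E$ and $1\le k<N$, we have $0\le\delta_k(\Pi y)\le\delta_k(y)_+$.
\end{lemma}
\begin{proof}
Suppose $\delta_k(\Pi y)>0$ and put $b=\Pi y-y\in\Cn^*$. By \eqref{eq:abel} and \eqref{eq:proj}, $S_k(b)=0$. Then $\omega_kb_k=-S_{k-1}(b)\le0$ and $\omega_{k+1}b_{k+1}=S_{k+1}(b)\ge0$. So $\delta_k(b)\le0$.
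\end{proof}

We use the following form of Kato's inequality. Let $\K\subset E$ be closed and convex, let $D\in W^{2,p}_{\rm loc}$ with $p>d$, and let $R$ be $D$ minus its projection onto $\K$. The function $\dist(\cdot,\K)$ is convex, and it is $C^1$ outside $\K$. Mollifying it, we obtain
\begin{equation}\label{eq:kato}
 \Delta|R|\ge\ip{R/|R|}{\Delta D}\qquad\text{weakly in }\{R\ne0\}.
\end{equation}

\subsection{First variation}
\begin{lemma}\label{lem:EL}
A map $U:\Om\to\Cn$ is a solution if and only if $U\in W^{2,p}_{\rm loc}$ for all $p<\infty$ and its multiplier $M=f-\Delta U$ satisfies
\begin{equation}\label{eq:EL}
 M\in\Cn^*,\qquad \ip MU=0\qquad\text{a.e.}
\end{equation}
In that case $S_k(M)=0$ a.e.\ in $\{g_k>0\}$. Moreover, for a.e.\ $x$, the value $\Delta u_i(x)$ is the weighted mean of $f$ over the membranes that touch $u_i$ at $x$.
\end{lemma}
\begin{proof}
This is classical \cite{CV85}; we recall the argument to cover general masses. In a ball $B\Subset\Om$, minimize $\J(V,B)+\ep^{-1}\int_B\dist^2(V,\Cn)$ among $E$-valued maps with the trace of $U$. Then $\Delta V=f+\ep^{-1}(V-\Pi V)$. By \eqref{eq:kato}, the function $\phi=\dist(V,\Cn)\in H^1_0(B)$ satisfies $\Delta\phi\ge\ep^{-1}\phi-|f|$ where it is positive. Thus $\phi\le\ep|f|$ and $|\Delta V|\le2|f|$. As $\ep\downarrow0$, the map $V$ converges to the constrained minimizer, which is $U$ by strict convexity. So $\Delta U$ is bounded.

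By convexity, minimality is now equivalent to $\ip M{a-U}\ge0$ a.e.\ for all $a\in\Cn$, and this is \eqref{eq:EL}. By \eqref{eq:abel}, $S_k(M)g_k=0$ for each $k$. Finally, $\Delta g_k=0$ a.e.\ in $\{g_k=0\}$. These two facts determine $\Delta U$ as stated.
\end{proof}

In particular $|\Delta U|\le|f|$. A locally bounded sequence of solutions therefore has a subsequence that converges in $C^1_{\rm loc}$, and the limit satisfies \eqref{eq:EL}. Harnack's inequality for the nonnegative gaps and the gradient estimate give
\begin{equation}\label{eq:growth}
 |U|\le Cr^2,\quad|\nabla U|\le Cr\quad\text{in }B_r(z),\qquad\text{if }U(z)=0\text{ and }B_{2r}(z)\subset\Om.
\end{equation}
Next, let $\phi\ge0$ be continuous with $\Delta\phi\ge a>0$ in $\{\phi>0\}$. Comparison with $\frac a{2d}|\cdot-x|^2$ shows that
\begin{equation}\label{eq:deadcore}
 \sup_{B_r(x)}\phi<\frac{ar^2}{2d}\quad\Longrightarrow\quad\phi(x)=0.
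\end{equation}
This applies to each gap, because Lemma~\ref{lem:EL} gives $\Delta g_k\ge\delta_k(f)$ in $\{g_k>0\}$.

\subsection{Basic operations}\label{sec:operations}
Three operations produce new solutions from old ones.
\begin{enumerate}
\item \emph{Rescaling.} The map $U_{x_0,r}(x)=r^{-2}U(x_0+rx)$ is a solution. We write $U_r=U_{0,r}$.
\item \emph{Splitting.} Suppose that $g_{j-1}>0$ and $g_\ell>0$ in a ball, where a condition is omitted if $j=1$ or $\ell=N$. Then $(u_j,\dots,u_\ell)$, normalized as in \eqref{eq:mean}, is a solution in that ball.
\item \emph{Merging.} Suppose that $g_k\equiv0$ in a ball. Replace $u_k,u_{k+1}$ by one membrane of mass $\omega_k+\omega_{k+1}$, whose force is the weighted mean of $f_k,f_{k+1}$. The result is a solution in that ball.
\end{enumerate}
Splitting and merging change neither $g_i$ nor $S_i(M)$ for the gaps that remain, so \eqref{eq:EL} is preserved. They lead to only finitely many sets of masses and forces. We choose all universal constants to work for each of these sets.

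\section{Gluing of two solutions}

In this section we compare the gaps of two solutions and deduce that flat free boundaries are Lipschitz. Note that $U-\widetilde U\in\Cn$ says exactly that each gap of $U$ is at least the corresponding gap of $\widetilde U$.

\subsection{A pair of competitors}
\begin{lemma}\label{lem:pair}
Let $U$ and $\widetilde U$ be solutions with forces $f$ and $(1+t)f$, where $t\ge0$. Let $\K$ be one of $\{0\}$, $\Cn$, $\Cn^*$. Let $R$ be $D=U-\widetilde U$ minus its projection onto $\K$. Then
\begin{equation}\label{eq:pair}
 \ip R{\Delta D}\ge-t\ip Rf\qquad\text{a.e.}
\end{equation}
If $\K=\Cn^*$, the same holds when $U$ is the average of two solutions with force $f$.
\end{lemma}
\begin{proof}
\emph{Step 1.} We check that the two competitors
\[
 U-R\qquad\text{and}\qquad\widetilde U+R
\]
are both ordered. In the three cases $R$ equals $D$, $D-\Pi D$ and $-\Pi(-D)$. In each case Lemma~\ref{lem:gap} shows that $\delta_k(R)$ lies between $0$ and $\delta_k(D)=g_k-\widetilde g_k$. Hence $-\widetilde g_k\le\delta_k(R)\le g_k$, as required.

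\emph{Step 2.} Let $M$ and $\widetilde M$ be the two multipliers. Testing \eqref{eq:EL} with the two competitors gives
\[
 0\le\ip M{U-R}=-\ip MR,\qquad 0\le\ip{\widetilde M}{\widetilde U+R}=\ip{\widetilde M}R.
\]
Since $\Delta D=-tf-M+\widetilde M$, adding these inequalities proves \eqref{eq:pair}.

If $U$ is an average of solutions, it is still ordered and $M=f-\Delta U$ still lies in $\Cn^*$. For $\K=\Cn^*$ we have $-R\in\Cn$, so $-\ip MR\ge0$ holds automatically. The rest is unchanged.
\end{proof}

Take $t=0$ and $\K=\{0\}$. The difference $D$ of two solutions then satisfies $\ip D{\Delta D}\ge0$, and $|D|$ is subharmonic by \eqref{eq:kato}. Comparing a solution with its translates and rescalings, and passing to the limit, we find that
\begin{equation}\label{eq:subharmonic}
 |\p_eU|\quad\text{and}\quad|x\cdot\nabla U-2U|\quad\text{are subharmonic}.
\end{equation}
For $t>0$, the strict ordering of the forces gives a definite gain.

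\begin{proposition}[Gluing]\label{prop:gluing}
There is a universal $c_1>0$ with the following property. Let $U$ and $\widetilde U$ be solutions in $B_r(x)$ with forces $f$ and $(1+t)f$, where $t>0$, and let $\K\in\{\Cn,\Cn^*\}$. If
\[
 \dist(U-\widetilde U,\K)\le c_1tr^2\qquad\text{in }B_r(x),
\]
then $U(x)-\widetilde U(x)\in\K$.
\end{proposition}
\begin{proof}
For both choices of $\K$ we have $-R\in\Cn^*$, so $-\ip Rf\ge c|R|$ by \eqref{eq:acute}. Thus \eqref{eq:kato} and \eqref{eq:pair} give $\Delta|R|\ge ct$ in $\{R\ne0\}$. Now apply \eqref{eq:deadcore} to $|R|$.
\end{proof}

\begin{corollary}\label{cor:monotone}
Let $U$ be a solution in $B_r(x)$, let $e\in\R^d$ be any vector, and let $\K\in\{\Cn,\Cn^*\}$. Set $c_0=c_1/8$. If $\dist(\p_eU-U,\K)\le c_0r^2$ in $B_r(x)$, then $\p_eU(x)\in\K$.
\end{corollary}
\begin{proof}
The maps $U(\cdot+te)$ and $(1+t)U$ are solutions with forces $f$ and $(1+t)f$. Their difference, divided by $t$, converges to $\p_eU-U$ uniformly in $B_{r/2}(x)$ as $t\downarrow0$. So Proposition~\ref{prop:gluing} applies in $B_{r/2}(x)$ for small $t$, and in the limit $\p_eU(x)-U(x)\in\K$. Finally $U(x)\in\Cn\subset\K$.
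\end{proof}

\subsection{Lipschitz free boundaries}
\begin{definition}
Let $\sigma>0$. A solution has \emph{slope at most $\sigma$ in the direction $\nu$} in an open set if, in that set,
\[
 |\nabla g_k-(\p_\nu g_k)\nu|\le\sigma\,\p_\nu g_k\qquad\text{for all }k.
\]
\end{definition}
Each gap is then nondecreasing along every vector $e$ with $e\cdot\nu\ge\sigma|e-(e\cdot\nu)\nu|$. The property is preserved by the operations of Section~\ref{sec:operations}.

\begin{proposition}\label{prop:lip}
Let $U$ be a solution in $B_1$ with $\|U-P_\nu\|_{L^2(B_1)}\le\ep$, where $\ep>0$ is universally small. Then $U$ has slope at most $C\ep$ in the direction $\nu$ in $B_{1/4}$.
\end{proposition}
\begin{proof}
Take $\nu=e_d$ and put $w=U-P$. Since $\ip w{\Delta w}\ge0$, the mean value and Caccioppoli inequalities give
\[
 \|w\|_{L^\infty(B_{3/4})}+\|\nabla w\|_{L^2(B_{3/4})}\le C\ep.
\]
We have $\nabla'U=\nabla'w$, so \eqref{eq:subharmonic} yields $|\nabla'U|\le C\ep$ in $B_{1/2}$. Since $\Delta w$ is bounded, interpolation also gives $|\nabla w|\le C\sqrt\ep$ there.

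Let $e=e_d+\tau$ with $\tau\perp e_d$ and $|\tau|\le c/\ep$. In $B_{1/2}$ we have
\[
 \p_dP-P=\left((x_d)_+-\tfrac12(x_d)_+^2\right)f\in\Cn,
\]
and therefore
\[
 \dist(\p_eU-U,\Cn)\le|\p_\tau U|+|\p_dw|+|w|\le C|\tau|\ep+C\sqrt\ep\le c_0/16
\]
if $c$ and $\ep$ are small. Corollary~\ref{cor:monotone} gives $\p_eg_k\ge0$ in $B_{1/4}$ for all $k$ and all such $\tau$. This is the claim.
\end{proof}

Conversely, a small slope implies closeness to the cone, provided that all free boundaries pass near the origin.

\begin{lemma}\label{lem:strip}
Let $0<\sigma\le1/100$. Let $U$ be a solution in $B_4$ with slope at most $\sigma$ in the direction $e_d$, and suppose that each $\Gamma_k$ meets $\overline B_\sigma$. Then the following hold in $B_1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $U=0$ where $x_d\le-6\sigma$, and all gaps are positive where $x_d\ge6\sigma$.
\item $|D^2(U-P)|\le C\sigma$ where $x_d\ge12\sigma$.
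\item $|\nabla(U-P)|\le C\sigma$ and $|U-P|\le C\sigma(|x_d|+\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The gap $g_k$ vanishes at a point of $\overline B_\sigma$ and is positive at points arbitrarily close to it. Monotonicity along segments then gives (a), in all of $B_4$. Apply \eqref{eq:growth} at $z=(x',-6\sigma)$ with $r=(x_d)_++7\sigma$. Together with the slope condition, this gives in $B_{3/2}$
\begin{equation}\label{eq:stripgrowth}
 |U|\le C((x_d)_++\sigma)^2,\qquad|\nabla U|\le C((x_d)_++\sigma),\qquad|\nabla'U|\le C\sigma((x_d)_++\sigma).
\end{equation}
Let $x\in B_1$ with $x_d\ge12\sigma$. By (a), $\Delta U=f$ in $B_{x_d/2}(x)$. So $\nabla'U$ is harmonic in this ball and bounded by $C\sigma x_d$, and hence $|\nabla\nabla'U(x)|\le C\sigma$. The remaining second derivative is $\p_{dd}(U-P)=-\sum_{i<d}\p_{ii}U$. This proves (b).

For $x_d\le12\sigma$, part (c) follows from \eqref{eq:stripgrowth}. For larger $x_d$, integrate (b) in the vertical direction.
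\end{proof}

\section{Weiss monotonicity and a \L ojasiewicz inequality}

In this section we show that a solution close to the half-space cones, but not equal to one, is quantitatively non-homogeneous.

\subsection{Weiss formula}
For a solution $U$ defined near $\overline B_1$, set
\[
 \W(U)=\int_{B_1}\left(|\nabla U|^2+2\ip fU\right)dx-2\int_{\p B_1}|U|^2\,dS,\qquad
 Z_U=x\cdot\nabla U-2U,\qquad \D(U)=\|Z_U\|_{L^2(\p B_1)}.
\]
The value $\W(P_\nu)=\W(P)$ does not depend on $\nu$.

\begin{lemma}\label{lem:weiss}
For $0<r\le1$,
\begin{equation}\label{eq:weiss}
 r\frac d{dr}\W(U_r)=2\D(U_r)^2.
\end{equation}
For $1/16\le r\le1$,
\begin{equation}\label{eq:scales}
 \D(U_r)+\|Z_{U_r}\|_{L^2(B_1)}+\|U_r-U\|_{L^2(B_1)}\le C\D(U).
\end{equation}
\end{lemma}
\begin{proof}
We have $r\p_rU_r=Z_{U_r}$. Differentiating and integrating by parts, the left side of \eqref{eq:weiss} equals
\[
 2\int_{B_1}\ip{f-\Delta U_r}{Z_{U_r}}\,dx+2\D(U_r)^2.
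\]
Where a gap vanishes, so does its gradient, and hence so does the corresponding $\delta_k(Z_{U_r})$. The first integrand is therefore zero by \eqref{eq:abel} and Lemma~\ref{lem:EL}.

By \eqref{eq:subharmonic}, the spherical means of $|Z_U|^2$ are nondecreasing in the radius. This bounds the first two terms in \eqref{eq:scales}. The third is bounded by integrating $r\p_rU_r=Z_{U_r}$.
\end{proof}

\subsection{One-dimensional profiles}
At the scale of the strip in Lemma~\ref{lem:strip}, a solution looks one-dimensional. The possible profiles have an explicit form.

\begin{lemma}\label{lem:profile}
Let $V(t)$ be a solution on $\R$ with $V'\in\Cn$. Suppose that $V'(t)=tf+\beta$ for large $t$, where $\beta\in E$. Then $V'(t)=\Pi(tf+\beta)$ for all $t$.
\end{lemma}
\begin{proof}
With $M=f-V''$, we have
\[
 b(t):=V'(t)-(tf+\beta)=\int_t^\infty M(s)\,ds\in\Cn^*.
\]
If $\delta_k(V'(t))>0$, then the nondecreasing gap $\delta_k(V)$ is positive on $(t,\infty)$, and so $S_k(b(t))=0$. Thus $\ip{V'}b=0$, and \eqref{eq:proj} identifies $V'$.
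\end{proof}

For $\beta\in E$ with $\ip\beta f=0$, define
\[
 m(\beta)=\int_\R t\,\frac d{dt}\ip\beta{\Pi(tf+\beta)}\,dt.
\]
The integrand has compact support, since $\Pi(tf+\beta)$ equals $0$ for $t\ll0$ and $tf+\beta$ for $t\gg0$. The next lemma is the obstruction to rotating the free boundaries independently.

\begin{lemma}\label{lem:obstruction}
If $\beta\ne0$ and $\ip\beta f=0$, then $m(\beta)+m(-\beta)>0$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Consider the $C^1$ and $2$-homogeneous function
\[
 \Xi(y)=|y|^2-|\Pi y|^2-|\Pi(-y)|^2,\qquad \tfrac12\nabla\Xi(y)=y-\Pi y+\Pi(-y).
\]
Since $\ip y{\Pi y}=|\Pi y|^2$ and $\ip y{\Pi(-y)}=-|\Pi(-y)|^2$, expanding the square gives
\[
 \Xi(y)=|y-\Pi y+\Pi(-y)|^2+2\ip{\Pi y}{\Pi(-y)}.
\]
By \eqref{eq:acute}, $\Xi\ge0$, with equality exactly on $\Cn\cup(-\Cn)$. No nonzero element of this set is orthogonal to $f$. Hence $\Xi(\beta)>0$.

\emph{Step 2.} Put $y=tf+\beta$, and substitute $-t$ for $t$ in $m(-\beta)$. Since $\ip\beta y$ is constant in $t$, we get
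\[
 m(\beta)+m(-\beta)=\int_\R t\,\frac d{dt}\ip\beta{\Pi y-\Pi(-y)-y}\,dt=\frac12\int_\R\ip\beta{\nabla\Xi(y)}\,dt.
\]
There are no boundary terms, because $\Xi(y)$ and $\nabla\Xi(y)$ vanish for large $|t|$. Euler's identity gives $\ip\beta{\nabla\Xi(y)}=2\Xi(y)-t\frac d{dt}\Xi(y)$. Integrating by parts once more,
\[
 m(\beta)+m(-\beta)=\frac32\int_\R\Xi(tf+\beta)\,dt>0.\qedhere
\]
\end{proof}

\subsection{The \L ojasiewicz inequality}
Define the excess of $U$ by $\ep(U)=\min_{|\nu|=1}\|U-P_\nu\|_{L^2(B_1)}$.

\begin{proposition}\label{prop:loj}
There is a universal $\ep_2>0$ with the following property. Let $U$ be a solution near $\overline B_1$, and suppose that each $\Gamma_k$ meets $\overline B_\eta$, where $\eta>0$. If $\ep(U)+\D(U)+\eta\le\ep_2$, then
\begin{align}
 \ep(U)&\le C\left(\D(U)^{1/2}+\eta\right),\label{eq:loj1}\\
 |\W(U)-\W(P)|&\le C\left(\D(U)^{3/2}+\eta^3\right).\label{eq:loj2}
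\end{align}
\end{proposition}
\begin{proof}
After a rotation, $\ep(U)$ is attained at $\nu=e_d$. By Proposition~\ref{prop:lip}, the rescaling $U_{1/16}$ satisfies the hypotheses of Lemma~\ref{lem:strip} with $\sigma=C(\ep(U)+\eta)$.

Suppose that \eqref{eq:loj1} fails for every choice of the constants. Then there are solutions $U^j$ such that, with $\ep_j=\ep(U^j)>0$ and $\D_j=\D(U^j)$,
\begin{equation}\label{eq:contra}
 \ep_j\to0,\qquad\D_j/\ep_j^2\to0,\qquad\eta_j/\ep_j\to0.
\end{equation}
Put $\widehat U^j=(U^j)_{1/16}$. Lemma~\ref{lem:strip} applies to $\widehat U^j$ with $\sigma=K\ep_j$, for a universal $K$.

\emph{Step 1. The linearized solution.} The maps $w_j=(\widehat U^j-P)/\ep_j$ are bounded and equi-Lipschitz in $B_1$. Along a subsequence they converge uniformly to a map $w$ that vanishes in $\{x_d\le0\}$ and is harmonic in $\{x_d>0\}$. By \eqref{eq:scales} and \eqref{eq:contra}, $x\cdot\nabla w=2w$. The odd reflection of $w$ is thus a harmonic quadratic polynomial, so
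\[
 w=(x_d)_+\,\beta(x'),\qquad\beta:\R^{d-1}\to E\text{ linear}.
\]
Again by \eqref{eq:scales}, $(U^j-P)/\ep_j\to w$ in $L^2(B_1)$. Hence $\|w\|_{L^2(B_1)}=1$ and $\beta\not\equiv0$. Since $e_d$ is the optimal direction, $U^j-P$ is orthogonal in $L^2(B_1)$ to $(x_d)_+x_if$ for $i<d$. The same is true of $w$, which means that
\begin{equation}\label{eq:orth}
 \ip{\beta(x')}f=0\qquad\text{for all }x'.
\end{equation}

\emph{Step 2. The profile in the strip.} Fix $x'$ with $|x'|<1/2$ and set
\[
 V_j^{x'}(y)=\ep_j^{-2}\,\widehat U^j\big((x',0)+\ep_jy\big).
\]
By Lemma~\ref{lem:strip}(c), these solutions are locally bounded. Their slopes tend to zero, so any subsequential limit is a solution $V(t)$ of the single variable $t=y_d$, with $V'\in\Cn$. By Lemma~\ref{lem:strip}(a), $V=0$ for $t<-6K$ and $V''=f$ for $t>6K$. For $t\ge12K$,
\[
 \p_dV_j^{x'}(0,t)=tf+\p_dw_j(x',\ep_jt)\longrightarrow tf+\beta(x').
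\]
Indeed, $\p_dw_j\to\beta$ locally uniformly in the open upper half-ball, and $|D^2w_j|\le C$ in $\{x_d\ge12K\ep_j\}$ by Lemma~\ref{lem:strip}(b). Lemma~\ref{lem:profile} gives $V'(t)=\Pi(tf+\beta(x'))$. This determines the limit, which we call $V^{x'}$, so the whole sequence converges.

\emph{Step 3. The obstruction.} Fix a radial function $\zeta\in C_c^\infty(B_{1/2})$ with $\zeta\ge0$ and $\zeta=1$ near $0$. Let $\psi=x_d\,\beta(x')$ and
\[
 I_j=\int\zeta\,\ip\psi{\Delta\widehat U^j}\,dx.
\]
We evaluate $I_j$ in two ways. Since $\psi$ is harmonic and $2$-homogeneous, two integrations by parts give
\[
 I_j=-\int\frac{\p_r\zeta}{|x|}\,\ip\psi{Z_{\widehat U^j}}\,dx.
\]
So $|I_j|\le C\D_j$ by \eqref{eq:scales}, and $I_j/\ep_j^2\to0$.

On the other hand, $\ip\beta{\Delta\widehat U^j}$ vanishes for $|x_d|>6K\ep_j$, by \eqref{eq:orth} and Lemma~\ref{lem:strip}(a). Choose $\chi\in C_c^\infty(\R)$ with $\chi(t)=t$ for $|t|\le6K$. We may replace the factor $x_d$ in $I_j$ by $\ep_j\chi(x_d/\ep_j)$ and move the Laplacian onto the test function. We have
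\[
 \Delta\big(\ep_j\chi(x_d/\ep_j)\,\zeta\beta\big)=\ep_j^{-1}\chi''(x_d/\ep_j)\,\zeta\beta+O(1),
\]
with support in a strip of width $O(\ep_j)$ on which $\widehat U^j=O(\ep_j^2)$. Therefore
\[
 \frac{I_j}{\ep_j^2}=\iint\zeta(x',\ep_jt)\,\chi''(t)\,\ip{\beta(x')}{V_j^{x'}(0,t)}\,dt\,dx'+O(\ep_j).
\]
We pass to the limit by Step 2 and dominated convergence. The function $\ip{\beta(x')}{(V^{x'})''}$ is supported in $[-6K,6K]$, so
\[
 \int\chi''\ip{\beta(x')}{V^{x'}}\,dt=\int t\,\ip{\beta(x')}{(V^{x'})''}\,dt=m(\beta(x')).
\]
As $\zeta$ is even and $\beta$ is odd,
\[
 \lim_{j\to\infty}\frac{I_j}{\ep_j^2}=\frac12\int\zeta(x',0)\big[m(\beta(x'))+m(-\beta(x'))\big]\,dx'.
\]
This is positive by Lemma~\ref{lem:obstruction}. The contradiction proves \eqref{eq:loj1}.

\emph{Step 4. The Weiss energy.} Return to a fixed $U$, and write $\widehat U=U_{1/16}$ and $\D=\D(U)$. Let $\widehat M$ and $M_P$ be the multipliers of $\widehat U$ and $P$. Since $Z_P=0$, integration by parts gives
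\[
 \W(\widehat U)-\W(P)=\int_{\p B_1}\ip{\widehat U-P}{Z_{\widehat U}}\,dS+\int_{B_1}\ip{\widehat U-P}{\widehat M+M_P}\,dx.
\]
Apply Lemma~\ref{lem:strip} with $\sigma=C(\ep(U)+\eta)$. The first integral is at most $C\sigma\D$ in absolute value. The second integrand vanishes for $|x_d|>6\sigma$ and is $O(\sigma^2)$ elsewhere. Moreover, $0\le\W(U)-\W(\widehat U)\le C\D^2$ by Lemma~\ref{lem:weiss}. Hence
\[
 |\W(U)-\W(P)|\le C\left(\sigma\D+\sigma^3+\D^2\right).
\]
By \eqref{eq:loj1} we have $\sigma\le C(\D^{1/2}+\eta)$. Since $\D\le1$, Young's inequality gives \eqref{eq:loj2}.
\end{proof}

\section{Regularity near the half-space cone}

In this section we prove the main theorem. We write $Q=B'_{1/10}\times(-1/10,1/10)$, where $B'_r$ is a ball in $\R^{d-1}$.

\begin{theorem}\label{thm:main}
There are universal $\ep_0,C>0$ with the following property. Let $U$ be a solution in $B_1$ with
\[
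 \|U-P\|_{L^\infty(B_1)}\le\ep_0.
\]
Then for each $1\le k<N$ there is $h_k\in C^1(B'_{1/10})$ such that
\[
 \{g_k>0\}\cap Q=\{x_d>h_k(x')\}\cap Q,\qquad |h_k|\le\frac1{20},\qquad|\nabla h_k|\le1,
\]
and
\begin{equation}\label{eq:modulus}
 |\nabla h_k(x')-\nabla h_k(y')|\le\frac C{\big|\log|x'-y'|\big|}\qquad\text{for }x'\ne y'\text{ in }B'_{1/10}.
\end{equation}
\end{theorem}

We first treat the case where all free boundaries pass very close to one point, and then reduce to that case by splitting and merging.

\subsection{Decay of the slope}
\begin{proposition}\label{prop:decay}
There are universal $\ep_1,T_0>0$ with the following property. Let $T\ge T_0$, and let $U$ be a solution in $B_4$ with slope at most $\ep_1$ in the direction $e_d$. If each $\Gamma_k$ meets $\overline B_{e^{-2T}}$, then $U$ has slope at most $C/T$ in some direction in $B_{e^{-T}/4}$.
\end{proposition}
\begin{proof}
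For $0\le s\le T$, the solution $U_{e^{-s}}$ has slope at most $\ep_1$ in $B_4$, and its free boundaries meet $\overline B_\eta$ with $\eta=e^{-T}$. If $T_0$ is large, Lemma~\ref{lem:strip} shows that $U_{e^{-s}}$ is within $C\ep_1$ of $P$ in $C^1(\overline B_1)$. So Proposition~\ref{prop:loj} applies to it once $\ep_1$ is small. Set
\[
 y(s)=\W(U_{e^{-s}})-\W(P),\qquad\D(s)=\D(U_{e^{-s}}).
\]
By \eqref{eq:weiss}, \eqref{eq:loj2} and $\eta\le1/T$,
\[
 y'=-2\D^2,\qquad|y|\le C\left(\D^{3/2}+T^{-3}\right)\qquad\text{on }[0,T].
\]

Suppose that $\D\ge AT^{-2}$ on all of $[0,T]$, for some $A\ge1$. Then $y'\le-c|y|^{4/3}$, with $c$ independent of $A$. If $y(T/3)>0$, then $y>0$ and $(y^{-1/3})'\ge c/3$ on $[0,T/3]$. Hence $y(T/3)\le CT^{-3}$ in any case. The same argument for $-y$ on $[2T/3,T]$ gives $y(2T/3)\ge-CT^{-3}$. Therefore
\[
 \frac23A^2T^{-3}\le\int_{T/3}^{2T/3}2\D^2\,ds=y(T/3)-y(2T/3)\le CT^{-3},
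\]
which bounds $A$ by a universal constant.

Consequently $\D(s)\le CT^{-2}$ for some $s\in[0,T]$. By \eqref{eq:loj1}, $\ep(U_{e^{-s}})\le C/T$. Proposition~\ref{prop:lip} now bounds the slope of $U$ by $C/T$ in $B_{e^{-s}/4}\supset B_{e^{-T}/4}$.
\end{proof}

\subsection{Reduction to a cluster of free boundaries}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1.} If $\ep_0$ is small, Proposition~\ref{prop:lip} shows that $U$ has slope at most $\ep_1$ in the direction $e_d$ in $B_{1/4}$. We may assume $\ep_1\le1$. Each gap is positive on $Q\cap\{x_d=1/20\}$, and by \eqref{eq:deadcore} it vanishes on $Q\cap\{x_d=-1/20\}$. Hence $\{g_k>0\}\cap Q$ is the region above the graph of an $\ep_1$-Lipschitz function $h_k$, with $|h_k|\le1/20$.

\emph{Step 2.} Fix $k$, a point $x_0\in\Gamma_k\cap Q$, and a universally small $r>0$. There are at most $N-2$ distances $\dist(x_0,\Gamma_j)$ with $j\ne k$. So one of the $N-1$ disjoint intervals
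\[
 \left(r^{(i+1)/N},\,r^{i/N}\right],\qquad1\le i\le N-1,
\]
contains none of them. Call it $(\rho,R]$. Then
\[
 \rho=r^{1/N}R\ge r,\qquad R\le r^{1/N},\qquad B_R(x_0)\subset B_{1/4}.
\]
Each $\Gamma_j$ either meets $\overline B_\rho(x_0)$ or misses $B_R(x_0)$. In the second case $g_j$ is positive throughout $B_R(x_0)$ or vanishes throughout it.

Split the stack at the gaps that are positive throughout $B_R(x_0)$, and keep the block that contains $g_k$. Within this block, merge across the gaps that vanish throughout $B_R(x_0)$. We obtain a solution $\widehat U$ in $B_R(x_0)$ that has $g_k$ among its gaps. Its slope is at most $\ep_1$, and all of its free boundaries meet $\overline B_\rho(x_0)$.

\emph{Step 3.} Apply Proposition~\ref{prop:decay} to $\widehat U_{x_0,R/4}$, with $e^{-2T}=4r^{1/N}$. For small $r$ we have $T\ge|\log r|/(3N)$ and
\[
 \frac R4\cdot\frac{e^{-T}}4=\frac18\,r^{1/(2N)}R\ge\rho\ge r.
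\]
Thus $\widehat U$ has slope at most $C/|\log r|$ in some direction $\nu$ in $B_r(x_0)$.

Wherever the graph of $h_k$ has a tangent plane in $B_r(x_0)$, its upward unit normal has nonnegative scalar product with every direction in the cone of monotonicity. So that normal is within $C/|\log r|$ of $\nu$. It follows that the essential oscillation of $\nabla h_k$ on $B'_{r/2}(x_0')\cap B'_{1/10}$ is at most $C/|\log r|$. This holds for all $x_0$ and all small $r$. Hence $h_k\in C^1$, and \eqref{eq:modulus} holds for nearby points. For the remaining pairs it follows from $|\nabla h_k|\le1$.
\end{proof}

\section{Cones with a thick contact set}

In this section we use the gluing principle with $\K=\Cn^*$ to obtain a criterion for regularity in terms of the contact set alone.

\subsection{Classification}
\begin{theorem}\label{thm:cones}
Let $U$ be a $2$-homogeneous solution in $\R^d$ such that $\{U=0\}$ has positive measure. Then
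\[
 U(x)=\tfrac12(x\cdot\nu)_+^2\,a
\]
for a unit vector $\nu$, where $a$ is obtained from $f$ by taking weighted means over blocks of consecutive indices.
\end{theorem}
\begin{proof}
The case $U\equiv0$ corresponds to a single block, so assume $U\not\equiv0$. Write $\Z=\{U=0\}$ and $s_k=S_k(U)$ for $1\le k<N$. Each $s_k$ is nonnegative and vanishes exactly on $\Z$.

\emph{Step 1. Convexity.} Fix $h\in\R^d$ and set
\[
 \overline U=\tfrac12\big(U(\cdot+h)+U(\cdot-h)\big),\qquad\phi=\dist(\overline U-U,\Cn^*).
\]
By \eqref{eq:kato} and the last assertion of Lemma~\ref{lem:pair}, $\phi$ is subharmonic. Since $D^2U$ is locally integrable and $0$-homogeneous, the means of $\phi$ over large balls are bounded by a multiple of $|h|^2$. So $\phi$ is bounded. It vanishes on $\Z$, where $\overline U-U=\overline U\in\Cn\subset\Cn^*$.

The cone $\Z$ has density $\vartheta>0$ at infinity. The mean value inequality on large balls gives $\sup\phi\le(1-\vartheta)\sup\phi$, and so $\phi\equiv0$. Thus each $s_k$ is convex, and $\Z$ is a closed convex cone with nonempty interior. Its complement is star-shaped about $-z$ for any interior point $z$ of $\Z$, and is therefore connected. Moreover,
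\begin{equation}\label{eq:recession}
 -e\in\Z\quad\Longleftrightarrow\quad\p_eU\in\Cn^*\text{ in }\R^d.
\end{equation}
Indeed, a convex function that vanishes on the ray through $-e$ is nondecreasing in the direction $e$. Conversely, if $\p_es_k\ge0$, then $2s_k(-e)=-\p_es_k(-e)\le0$.

\emph{Step 2. A strong maximum principle.} Let $-e\in\Z$ and $e\notin\Z$. We claim that $\p_es_k>0$ outside $\Z$ for all $k$. The set
\[
 A=\{x\notin\Z:\p_es_k(x)=0\text{ for some }1\le k<N\}
\]
is relatively closed in $\R^d\setminus\Z$. It does not contain $e$, because $\p_es_k(e)=2s_k(e)>0$. So it suffices to show that $A$ is open.

Let $x\in A$ and $b=\p_eU(x)\in\Cn^*$, with $S_k(b)=0$. Suppose first that $g_k(x)=0$. Let $\{j+1,\dots,\ell\}$ be the maximal block of membranes that touch $u_k$ at $x$, so that $j<k<\ell$. A gap that vanishes at $x$ has zero gradient there, so $b$ is constant on this block. Hence $S_k(b)$ is a strict convex combination of $S_j(b)\ge0$ and $S_\ell(b)\ge0$, and both must vanish. Since $U(x)\ne0$, at least one of $j,\ell$ is the index of a gap that is positive at $x$.

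We may therefore assume that $g_k(x)>0$. Near $x$ we then have $\Delta s_k=S_k(f)$, so $\p_es_k$ is harmonic and nonnegative. It vanishes at $x$, and hence near $x$. This proves the claim.

\emph{Step 3. Sliding.} Let $-e\in\p\Z$, and suppose that $e\notin\Z$. For large $\Lambda$ we have
\[
 \dist(\Lambda\p_eU-U,\Cn^*)\le c_0/8\qquad\text{in }\overline B_1.
\]
Where $|U|\le c_0/8$, this follows from \eqref{eq:recession}. On the compact set $\overline B_1\cap\{|U|\ge c_0/8\}$, it follows from Step 2.

For all $\tilde e$ close to $e$, the same bound holds with $\tilde e$ in place of $e$ and $c_0/4$ in place of $c_0/8$. Corollary~\ref{cor:monotone} gives $\p_{\tilde e}U\in\Cn^*$ in $B_{1/2}$, and then in $\R^d$ by homogeneity. By \eqref{eq:recession}, $-\tilde e\in\Z$. This contradicts $-e\in\p\Z$.

Hence $\p\Z$ lies in the proper linear subspace $L=\Z\cap(-\Z)$. Since $\p\Z$ disconnects $\R^d$, the subspace $L$ is a hyperplane and $\Z$ is a half-space. For $e\in L$, \eqref{eq:recession} gives $\p_eU\in\Cn^*\cap(-\Cn^*)=\{0\}$. So $U=\frac12(x\cdot\nu)_+^2a$ for some $a\in\Cn$. Outside $\Z$ we have $a=\Delta U$, and Lemma~\ref{lem:EL} identifies $a$.
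\end{proof}

\subsection{Regularity at points of positive density}
\begin{corollary}\label{cor:density}
Let $U$ be a solution, and let $\{j,\dots,\ell\}$, with $j<\ell$, be a maximal block of membranes that touch at $x_0\in\Om$. Suppose that
\[
 \limsup_{r\downarrow0}\frac{|\{u_j=u_\ell\}\cap B_r(x_0)|}{|B_r|}>0.
\]
Then there is a unit vector $\nu$ such that, for each $j\le k<\ell$, one of the following holds near $x_0$. Either $g_k\equiv0$, or $\Gamma_k$ is a $C^{1,\log}$ hypersurface through $x_0$ with normal $\nu$ at $x_0$.
\end{corollary}
\begin{proof}
After splitting and translating, we may assume that $x_0=0$ and that the block is the whole stack. Then $U(0)=0$ and $\{u_j=u_\ell\}=\{U=0\}$. Choose $r_i\downarrow0$ along which the upper density is attained. By \eqref{eq:growth}, a subsequence of $U_{r_i}$ converges in $C^1_{\rm loc}(\R^d)$ to a solution $U_0$.

The function $\W(U_r)$ is monotone and bounded for small $r$. So $\W((U_0)_r)$ is constant in $r$, and $U_0$ is $2$-homogeneous by \eqref{eq:weiss}. Uniform convergence gives
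\[
 |\{U_0=0\}\cap B_1|\ge\limsup_{i\to\infty}|\{U_{r_i}=0\}\cap B_1|>0.
\]
Theorem~\ref{thm:cones} then shows that $U_0=\frac12(x\cdot\nu)_+^2a$.

If $\delta_k(a)=0$, then \eqref{eq:deadcore}, applied to the $k$th gap of $U_{r_i}$ for large $i$, shows that $g_k\equiv0$ near $0$. Merge across all such gaps. If no gap remains, we are done. Otherwise $a$ becomes the force vector of the merged problem, and $U_0$ becomes its half-space cone. After a rotation, Theorem~\ref{thm:main} applies to the merged $U_{r_i}$ for large $i$.

Each remaining gap vanishes at $0$ and has a nonzero blowup, so its free boundary passes through $0$. That blowup vanishes on the half-space below the tangent plane of $\Gamma_k$ at $0$. Hence the normal there is $\nu$.
\end{proof}

\end{document}
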